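\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\rd{\mathrm d}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\cM{\mathcal M}
\def\Mbar{\overline{\mathcal M}}
\DeclareMathOperator{\APT}{APT}
\DeclareMathOperator{\G}{G}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\AJ}{AJ}
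\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\title{Filling obstructions of every genus and strong cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge 1$ and in every odd dimension at least three, we construct a closed contact manifold whose strong fillings are obstructed by holomorphic curves of genus $g$, and which has a contact form for which no collection of Reeb orbits bounds a surface of smaller genus. These manifolds have infinite algebraic planar torsion and admit no strong cobordism to an overtwisted manifold. This settles the higher-dimensional version of a question of Gay and Wendl. The genus of the obstruction defines a surjective hierarchy functor on the strong cobordism category, so there are infinitely many strong cobordism classes in each dimension. The proofs do not assume foundations for symplectic field theory in positive genus.
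\end{abstract}

\maketitle

\section{Introduction}

Rational symplectic field theory (RSFT) attaches to a contact manifold $Y$ its \emph{algebraic planar torsion} $\APT(Y)\in\N\cup\{\infty\}$. Moreno and Zhou \cite{MZ1} introduced this invariant as a genus zero counterpart of the algebraic torsion of Latschev and Wendl \cite{LW}. It vanishes for overtwisted manifolds and is infinite for strongly fillable ones. By \cite[Theorem 1.1]{MZ2}, its finiteness passes from the convex end of a strong cobordism to the concave end. Its value is not monotone under such cobordisms, so $\APT$ divides the strong cobordism category into just two parts. In this paper we show that this category has infinitely many levels in every dimension. They are distinguished by the genus of the holomorphic curves needed to obstruct fillings.

\subsection{A hierarchy functor from the genus}
Contact manifolds are closed and co-oriented, and may be disconnected or empty. We write $Y_-\preccurlyeq Y_+$ if there is a strong symplectic cobordism, not necessarily connected, with concave end $Y_-$ and convex end $Y_+$. Thus $Y$ is strongly fillable if $\emptyset\preccurlyeq Y$. Two contact manifolds lie in the same \emph{strong cobordism class} if there are such cobordisms in both directions.

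\begin{definition}
A \emph{Reeb surface} for a contact form $\alpha$ on $Y$ is a map to $Y$ from a compact connected oriented surface with non-empty boundary, which sends each boundary circle to a positively oriented, possibly multiply covered, closed Reeb orbit. The \emph{Reeb genus} $\rg(Y,\alpha)$ is the least genus of a Reeb surface, and is $\infty$ if there is none. The \emph{obstruction genus} of $Y$ is
\[
\G(Y):=\sup\{\rg(Y_-,\alpha_-)\mid Y_-\preccurlyeq Y,\ \alpha_-\text{ a contact form of }Y_-\}\in\N\cup\{\infty\}.
\]
\end{definition}

The formal properties of $\G$ follow quickly from known results.

\begin{proposition}\label{prop:functor}
If $Y_-\preccurlyeq Y_+$, then $\G(Y_-)\le\G(Y_+)$. We have $\G(Y\sqcup Y')=\min\{\G(Y),\G(Y')\}$. If $Y$ is strongly fillable, then $\G(Y)=\infty$. If $\APT(Y)<\infty$, then $\G(Y)=0$.
\end{proposition}

Our main theorem says that every intermediate value occurs, in every dimension.

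\begin{theorem}\label{thm:main}
For all $n\ge 2$ and $g\ge 1$, there is a closed connected contact manifold $Y_g$ of dimension $2n-1$ with the following properties.
\begin{enumerate}
\item\label{main1} $Y_g$ has a contact form of Reeb genus exactly $g$.
\item\label{main2} If $Y_-\preccurlyeq Y_g$, then $Y_-\ne\emptyset$ and every contact form of $Y_-$ has Reeb genus at most $g$. For a non-degenerate form and any compatible cylindrical almost complex structure, $\R\times Y_-$ contains a non-constant finite energy curve of genus at most $g$ without negative punctures.
\end{enumerate}
In particular, $\G(Y_g)=g$.
\end{theorem}

\begin{corollary}\label{cor:classes}
There is no strong cobordism from $Y_h$ to $Y_g$ when $h>g$. In every dimension $2n-1\ge3$, there are infinitely many strong cobordism classes of connected contact manifolds, and the partial order on all classes has chains of every finite length.
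\end{corollary}

\subsection{Obstructions beyond RSFT}
Gay \cite{Gay} and Wendl \cite[Question 1]{Wen} asked whether a contact $3$-manifold without strong fillings must have a strong cobordism to an overtwisted manifold. In dimension three the answer is no, for gauge-theoretic reasons: there are non-fillable manifolds with non-zero Floer-theoretic contact invariant \cite{LS}, and this invariant is natural under strong cobordisms by work of Hutchings and of Echeverria \cite{Ech}. These tools do not exist in higher dimensions. Moreno and Zhou \cite[\S1.2]{MZ2} proposed to attack the question there by finding a non-fillable manifold with infinite $\APT$. They suggested curves of positive genus as a source of obstructions, and noted the lack of any example. Zhou later showed that all non-fillable manifolds then known in dimensions at least five have finite $\APT$ \cite[Theorem A]{Zh}, and asked for filling obstructions that RSFT does not see \cite[Question 1.1]{Zh}.

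\begin{corollary}\label{cor:APT}
For all $n\ge2$ and $g\ge1$, the manifold $Y_g$ is not strongly fillable and $\APT(Y_g)=\infty$. It has no strong cobordism to a contact manifold with finite algebraic planar torsion, and in particular none to an overtwisted manifold.
\end{corollary}

\begin{remark}
Positive genus enters the proofs only through SFT compactness and the virtual fundamental class of one moduli space of \emph{closed} curves. We do not prove that $Y_g$ has finite algebraic torsion in the sense of \cite{LW}, a statement which presupposes the full SFT; see \S\ref{s5}.
\end{remark}

\subsection{The construction}
The manifold $Y_g$ is the concave boundary of a neighborhood of a symplectic normal crossing divisor $D\cup M$. The symplectic class is pulled back from a product of surfaces of genus $g$, and this gives the lower bound on the Reeb genus. The upper bound needs two ingredients.

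The first, in \S\ref{s2}, is a regular rigid curve $\sigma\subset D$ of genus $g$ and minimal area. Its normal bundle must have degree $g-1$ per complex dimension. This is exactly the largest Euler number of a flat plane bundle \cite{Mi}, and we take $\sigma$ to be the zero section of a sum of such bundles. We close them up by a variant of the Atiyah--Kodaira construction \cite{At,Ko} with the fiber orientation reversed. The local model is related to McDuff's Liouville domain with disconnected boundary \cite{McD}.

In \S\ref{s3} we give $D$ a normal bundle of large degree on $\sigma$. This is reminiscent of the left-handed fibered twists of Chiang, Ding and van Koert \cite{CDvK}. For concave neighborhoods of divisors, see Li--Mak \cite{LM} and McLean \cite{McL}.

The second ingredient, in \S\ref{s4}, is the Abel--Jacobi map. It produces a vector bundle with vanishing Euler class over the moduli space of curves homologous to $\sigma$, together with a section whose zeros are counted non-trivially. So the moduli space cannot be compact. For $n=2$ this resembles the relation of Ozsv\'ath and Szab\'o \cite{OS}, and in that case the non-fillability of $Y_g$ also follows from Seiberg--Witten theory. The passage from non-compactness to Reeb orbits on a concave end goes back to Hofer \cite{Ho}; compare \cite{ABW,SSZ}.

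\section{Rigid curves of higher genus}\label{s2}

Throughout the paper we fix $n\ge2$ and $g\ge1$, and set
\begin{equation}\label{eq:constants}
m=n-2,\qquad k=2g+n,\qquad d=k-1,\qquad r=d+1-g=g+n.
\end{equation}

\subsection{A fibration with a flat section}
Let $\Sigma$ be the double of a planar domain with $g+1$ boundary circles. It is a Riemann surface of genus $g$ with an antiholomorphic involution $c$. Let $\varpi$ be the area form of its conformal metric of constant curvature and area $1$. Consider the K\"ahler surface
\[
Q=\Sigma\times\overline\Sigma,\qquad \omega_Q=p_1^*\varpi-p_2^*\varpi .
\]
The diagonal $\Delta\subset Q$ is Lagrangian, and $\Delta\cdot\Delta=2g-2$. Fix a holomorphic line bundle $E\to\Sigma$ of degree $2k$, which is very ample, and a basis $\{\zeta_a\}$ of its sections. Then $L=E\boxtimes\overline E$ is very ample, $c_1(L)=2k[\omega_Q]$, and the holomorphic section
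\[
K=\sum_a\zeta_a\boxtimes\overline\zeta_a
\]
has no zeros on $\Delta$.

\begin{lemma}\label{lem:H}
For every finite set $\Lambda\subset\Sigma$, there is a smooth compact complex curve $H\subset Q$ which is disjoint from $\Delta$, transverse to $p_1^{-1}(\Lambda)$, and homologous to $\Delta$ modulo $2$.
\end{lemma}

\begin{proof}
The graph $\Gamma$ of $c$ is a complex curve in $Q$. The group $H_1(\Sigma)$ has a basis consisting of $g$ boundary circles, fixed by $c$, and $g$ doubled arcs, reversed by $c$. So $c$ acts trivially on homology modulo $2$ and has Lefschetz number zero. Therefore $[\Gamma]=[\Delta]$ modulo $2$ and $\Gamma\cdot\Delta=0$.

For large $j$, the bundle $L'=\cO(\Gamma)\otimes L^j$ is generated by finitely many holomorphic sections $\xi_i$. It has degree zero on $\Delta$, so there are continuous functions $\phi_i$ on $\Delta$ such that $\sum\phi_i\xi_i$ vanishes nowhere. The restrictions to $\Delta$ of the quotients $\zeta/K^l$, with $l\ge 0$ and $\zeta\in H^0(L^l)$, form a unital algebra. It contains the functions $\zeta_a\overline\zeta_b/\sum_e|\zeta_e|^2$, which separate points and are permuted by conjugation. By the Stone--Weierstrass theorem it is dense in $C(\Delta)$. Approximating the $\phi_i$, we get a holomorphic section of some $L'\otimes L^l$ without zeros on $\Delta$. This bundle is globally generated, so the zero set $H$ of a generic nearby section is smooth and transverse to $p_1^{-1}(\Lambda)$. Since $c_1(L)$ is even, $[H]=[\Gamma]$ modulo $2$.
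\end{proof}

\begin{proposition}\label{prop:S}
For every finite set $\Lambda\subset\Sigma$, there are a closed almost complex $4$-manifold $(S,J)$, a closed $2$-form $\Omega$ on $S$, a smooth map $q:S\to Q$ and a compact set $F\subset S$ with the following properties.
\begin{enumerate}
\item The map $\pi=p_1\circ q$ is $J$-holomorphic with connected regular fibers. It has finitely many critical values, none of them in $\Lambda$.
\item $[\Omega]=q^*[\omega_Q]$, and $\Omega(v,Jv)\ge0$ for all $v$. The form $\Omega+\pi^*\varpi$ tames $J$, and $\Omega$ tames $J$ outside $F$.
\item $F$ is a disk bundle in a flat symplectic plane bundle $\cV\to\Sigma$ of Euler number $g-1$ which has no non-zero parallel section. On $F$, the map $\pi$ is the bundle projection, $\Omega$ is the fiber form extended by zero on the horizontal planes, and $J$ preserves the horizontal planes.
\item There is a compact neighborhood $F'$ of $F$ on which $q^*K$ does not vanish, and outside which $q$ is holomorphic.
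\end{enumerate}
\end{proposition}

\begin{proof}
Take $H$ from Lemma \ref{lem:H}. Since $[H]+[\Delta]=0$ modulo $2$, there is a double cover $S^\circ\to Q\setminus\Delta$ which is branched along $H$ and has non-trivial monodromy around $\Delta$. It is a complex surface. The pullback of $\omega_Q$ is K\"ahler except along the ramification curve, where it vanishes on the kernel of the differential of the covering map. We correct it by adding a small multiple of $i\partial\bar\partial$ of a function which is supported near that curve and equals, close to it, the squared norm of a defining section. This defines $J$ and a K\"ahler form $\Omega$ away from $\Delta$.

Near $\Delta$, rescale the metric of $\Sigma$ to have curvature $-\kappa$, where $\kappa=0$ if $g=1$ and $\kappa=1$ otherwise. Let $a_0$ be its area. The unit tangent bundle $U\Sigma$ has the standard coframe $e_1,e_2,\psi$, with $e_1$ dual to the geodesic flow and
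\[
e_1\wedge e_2=a_0\varpi,\qquad \rd e_1=\psi\wedge e_2,\qquad \rd e_2=-\psi\wedge e_1,\qquad\rd\psi=\kappa\, e_1\wedge e_2 .
\]
Parametrize a punctured tubular neighborhood of $\Delta$ by $U\Sigma\times(0,\rho_1]$, sending $(v,\rho)$ with $v\in T_x\Sigma$ to $(x,\exp_x\rho v)$. Choose $\rho_1$ so small that this neighborhood avoids $K^{-1}(0)$ and the region near $H$ used above. The Jacobi equation gives
\[
a_0\,\omega_Q=-\rd\bigl(\mu\psi+\sqrt{\kappa\mu^2+2\mu}\;e_2\bigr),
\]
where $\mu=\cosh\rho-1$ if $\kappa=1$ and $\mu=\rho^2/2$ if $\kappa=0$. Let $\chi(\mu)$ be a smooth non-decreasing function which vanishes exactly on an interval $[0,\mu_0]$, $\mu_0>0$, and equals $1$ near $\mu(\rho_1)$. Put $f=\sqrt{\kappa\mu^2+2\mu\chi^2}$ and define
\begin{equation}\label{eq:Omega}
a_0\,\Omega=-\rd(\mu\psi+fe_2)=(\psi+f'e_2)\wedge(\rd\mu+fe_1)+(\mu\chi^2)'\,e_1\wedge e_2 .
\end{equation}
The coefficient $(\mu\chi^2)'$ is zero for $\mu\le\mu_0$ and positive for $\mu>\mu_0$. We lift $\Omega$ to $S^\circ$.

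Next we identify the region $\mu\le\mu_0$, where $f=\kappa\mu$. If $\kappa=0$, then $a_0\Omega=\psi\wedge\rd\mu$, and this region of $S^\circ$ is a punctured disk bundle in a flat bundle $\cV$ with holonomy in $\{\pm1\}$. We make the holonomy non-trivial by twisting $S^\circ$, if necessary, with an unbranched double cover of the first factor of $Q$.

If $\kappa=1$, the induced double cover of $U\Sigma$ is $\Pi\backslash SL_2(\R)$, where $\Pi$ is an isomorphic lift of the Fuchsian group of $\Sigma$. The left-invariant form $\psi+e_2$ satisfies $\rd(\psi+e_2)=e_1\wedge(\psi+e_2)$. Its kernel is thus a two-dimensional subalgebra, that is, the stabilizer of a line $\R w_0\subset\R^2$. So $\psi+e_2$ is a non-zero multiple of $\det(w_0,h^{-1}\rd h\,w_0)$. The equivariant diffeomorphism
\[
SL_2(\R)\times\R_{>0}\to\mathbb H\times(\R^2\setminus0),\qquad(h,\mu)\mapsto(h\cdot i,\sqrt\mu\,hw_0),
\]
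pulls back $\det(w,\rd w)$ to a non-zero multiple of $\mu(\psi+e_2)$. It identifies our region with a punctured disk bundle in $\cV=\Pi\backslash(\mathbb H\times\R^2)$, and $\Omega$ with a constant fiber form. The group $\Pi$ fixes no non-zero vector.

In both cases we obtain $S$ by filling in the zero section of $\cV$. We set $F=\{\mu\le\mu_0\}$ and $F'=\{\rho\le\rho_1\}$. The Euler number of $\cV$ is $\frac12\Delta\cdot\Delta=g-1$. On $F'$, let $J$ be the lift of the complex structure of $\Sigma$ on the planes $\ker(\psi+f'e_2)\cap\ker(\rd\mu+fe_1)$, and a complex structure tamed by $\Omega$ on the fibers. These planes are the flat horizontal planes on $F$, and the product ones where $\chi=1$. So $J$ can be chosen smooth along the zero section and equal to the complex structure of $S^\circ$ near $\partial F'$. The positivity statements follow from \eqref{eq:Omega}.

Let $q$ be the covering map, followed on $F'$ by a map $(v,\rho)\mapsto(v,\rho')$ with $\rho'=0$ near $\rho=0$ and $\rho'=\rho$ near $\rho_1$. On $F'$, the form $\Omega-q^*\omega_Q$ has a primitive which vanishes near $\partial F'$ and is a multiple of the smooth form $\mu(\psi+\kappa e_2)$ near the zero section. Hence $[\Omega]=q^*[\omega_Q]$. Finally, $H$ contains no fiber of $p_1$, since it misses $\Delta$. The critical values of $\pi$ are the finitely many critical values of $p_1|_H$, and each regular fiber is a double cover of $\overline\Sigma$ with at least one branch point.
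\end{proof}

\subsection{Fiber products}\label{ss:Z}
Apply Proposition \ref{prop:S} repeatedly to get $S_1,\dots,S_m$ with pairwise disjoint sets of critical values. Let also $S_0=F_0=F_0'=\Sigma\times\Sigma$, fibered by the first projection, with $\Omega_0=p_2^*\varpi$. The fiber product
\[
Z=S_0\times_\Sigma S_1\times_\Sigma\dots\times_\Sigma S_m
\]
is a closed almost complex manifold $(Z,J)$ of dimension $2n$, with a holomorphic map $\pi:Z\to\Sigma$. From now on, $F$ and $F'$ denote the fiber products of the $F_j$ and of the $F_j'$. Omitting pullbacks, we put
\[
\Omega=\sum_{j=0}^m\Omega_j,\qquad \omega=k(2\Omega+\pi^*\varpi),\qquad\cL=p_2^*E\otimes\bigotimes_{j=1}^mq_j^*L .
\]
The class $[\Omega]$ is integral and $c_1(\cL)=2k[\Omega]$. Again $\Omega(v,Jv)\ge0$, and $\Omega+\pi^*\varpi$ tames $J$, so $\omega$ is symplectic. Moreover $\Omega$ tames $J$ outside $F$. Indeed, if $\Omega(v,Jv)=0$ at such a point, then one component of $v$ vanishes. Hence $\rd\pi(v)=0$, and so $v=0$.

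Fix a regular value $x_0$ of $\pi$ and put $M=\pi^{-1}(x_0)$. This is a connected symplectic hypersurface. Two facts will be used later:
\begin{enumerate}
\item[(Z1)] The periods of $\omega|_M$ lie in $2k\Z$.
\item[(Z2)] The integral of $\omega$ over any closed connected oriented surface of genus less than $g$ mapped to $Z$ is zero.
\end{enumerate}
The second holds because $[\omega]$ is a linear combination of classes pulled back by maps $Z\to\Sigma$, and a map to $\Sigma$ from a surface of smaller genus has degree zero.

\subsection{A hypersurface containing rigid curves}
We obtain $D$ by smoothing a normal crossing divisor in $Z$. As in Donaldson's construction \cite{Do}, it is symplectic because its defining section is nearly holomorphic along its zero set.

\begin{proposition}\label{prop:D}
There are a transverse section $s$ of $\cL$, whose zero set $D$ meets $M$ transversely in a submanifold $B$, and an $\omega$-tame almost complex structure $J_D$ on $D$, with the following properties.
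\begin{enumerate}
\item\label{D1} The map $\pi|_D$ is $J_D$-holomorphic near $B$. In particular $B$ is $J_D$-complex and symplectic.
\item\label{D2} The derivative $\rd s$ identifies the symplectic normal bundle of $B$ in $M$ with $\cL|_B$, preserving orientations.
\item\label{D3} Every non-constant closed connected $J_D$-holomorphic curve has $\omega$-area at least $k$. Those of area $k$ are $2k$ disjoint embedded curves $\sigma_1,\dots,\sigma_{2k}$, each mapped biholomorphically to $\Sigma$ by $\pi$.
\item\label{D4} The germs of $(D,J_D)$ along the $\sigma_i$ are isomorphic, and the normal Cauchy--Riemann operator of $\sigma_i$ in $D$ is invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the section.} For $0\le i\le n$ and $1\le j\le m$, choose holomorphic sections $t_i$ of $E$ and $K_{ij}$ of $L$. We take $K_{ij}$ so close to $K$ that $q_j^*K_{ij}$ does not vanish on $F_j'$. The pullbacks of all these sections to $Z$ are then $J$-holomorphic near their zero sets. Since $E$ and $L$ are globally generated, Sard's theorem lets us choose them one after another, each transverse to zero on $Z$ and on all intersections formed from $M$ and the previous zero sets. Put $s_i=t_i\prod_jK_{ij}$, a section of $\cL$. As $n+1$ transverse hypersurfaces in $Z$ do not meet, $s_0,\dots,s_n$ have no common zero. Let $\beta$ be a cut-off function equal to $0$ near $F$ and to $1$ outside $F'$, and set
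\[
s=s_0+\beta\sum_{i=1}^n\delta^is_i,\qquad\delta>0 .
\]
We claim that along $s^{-1}(0)$, uniformly as $\delta\to0$,
\begin{equation}\label{eq:estimate}
\partial s\neq0,\qquad|\bar\partial s|=o(|\partial s|),\qquad\text{and near $M$}\quad|\partial s|=O\bigl(\bigl|\partial s|_{\ker\rd\pi}\bigr|\bigr).
\end{equation}

On $F'$ this holds because $s\to s_0$ in $C^1$, and $s_0$ is $t_0$ times a nowhere vanishing factor. The rest of $Z$ is covered by finitely many charts in which
\[
s_i=u_i\prod_{l\in A_i}z_l .
\]
Here $u_i$ is smooth and bounded away from zero, the index sets $A_i$ are disjoint, and the $z_l$ are $J$-holomorphic functions. Their differentials, together with $\rd\pi$ in the charts near $M$, are uniformly linearly independent.

At a zero of $s$, put $T=\max_i\delta^i|s_i|>0$. Then
\[
\rd s=\sum_lc_l\,\rd z_l+O(T),\qquad\text{where }c_lz_l=\delta^is_i\text{ for }l\in A_i .
\]
Since $\sum\delta^is_i=0$, there are two indices $i<i'$ whose terms have absolute value at least $T/n$. From $\delta^i|s_i|\le T\le n\delta^{i'}|s_{i'}|$ we get $|s_i|=O(\delta)$. For small $\delta$, some $l\in A_i$ therefore has $|z_l|=O(\delta^{1/n})$, and so $T\le n|c_lz_l|=O(\delta^{1/n})|c_l|$. Thus $\rd s$ agrees with the non-zero complex linear form $\sum c_l\rd z_l$ up to a relative error $O(\delta^{1/n})$. This proves \eqref{eq:estimate}. For small $\delta$, the transversality statements and \eqref{D2} follow.

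\emph{Step 2: the almost complex structure.} By \eqref{eq:estimate} and a partition of unity, there is a section $\upsilon$ of $TZ\otimes\cL^{-1}$ along $D$ with $\partial s(\upsilon)=1$ and $|\upsilon||\partial s|=O(1)$, and with $\rd\pi(\upsilon)=0$ near $B$. The map
\[
TD\to\ker\partial s,\qquad v\mapsto v-\upsilon\,\partial s(v)=v+\upsilon\,\bar\partial s(v),
\]
is $o(1)$-close to the inclusion, so it is an isomorphism. Let $J_D$ be the pullback of $J$ by this map. Then \eqref{D1} holds, and $\Omega+\pi^*\varpi$ tames $J_D$ for small $\delta$. On a fixed open neighborhood of $F$ we have $D=\{t_0=0\}$ and $J_D=J$. On the compact complement of this neighborhood, $\Omega$ tames $J$, and hence tames $J_D$ for small $\delta$. So $\Omega(v,J_Dv)\ge0$ on $D$, with equality for $v\ne0$ only if $v$ is a horizontal vector at a point of $F$. In particular $\omega$ tames $J_D$.

\emph{Step 3: the curves.} For a non-constant closed $J_D$-holomorphic curve $u$, consider the integers $a=\int u^*\Omega$ and $b=\int u^*\pi^*\varpi$. By Step 2, $a\ge0$ and $a+b\ge1$. So the area $k(2a+b)$ is at least $k$, with equality only if $a=0$ and $b=1$. In that case $u$ lies in $F$ and is horizontal, and $\pi\circ u$ is a holomorphic map of degree one. Now $D\cap F$ consists of $2k$ copies of a neighborhood of the zero section in $\cV_1\oplus\dots\oplus\cV_m$, one for each zero of $t_0$. The curve $u$ is a parallel section in one of them, hence the zero section. This proves \eqref{D3} and the first part of \eqref{D4}.

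The normal operator of the zero section is $\xi\mapsto(\nabla\xi)^{0,1}$ on $\bigoplus\cV_j$. Each $\cV_j$ has degree $g-1$, so the index is zero. If $\xi$ is in the kernel, its pullback of the fiber form is pointwise non-negative and vanishes only where $\nabla\xi=0$. The fiber form is exact, so $\xi$ is parallel by Stokes' theorem. Thus $\xi=0$.
\end{proof}

We discard any components of $D$ that miss $M$. They contain none of the $\sigma_i$, and $D\cup M$ is then connected.

\section{Symplectic caps}\label{s3}

We now place $D\cup M$ in a new symplectic manifold, in which the normal bundle of $D$ has degree $d$ on each $\sigma_i$. In $Z$ that degree is zero.

Angles take values in $\R/\Z$. On a Hermitian line bundle, a unitary connection is given by a $1$-form $\gamma$ off the zero section with $\gamma(\partial_\theta)=1$. Its curvature $-\rd\gamma$ represents the first Chern class. If $\mu$ is the squared norm, then $\mu\gamma$ extends smoothly over the zero section.

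\subsection{The plumbing}\label{ss:plumbing}
Give $P=\cL\otimes\pi^*\cO(kx_0)$ a unitary connection with curvature $\omega$. Let $\nu=P|_B$, with connection form $\gamma$ and squared norm $\mu_1$.

By Proposition \ref{prop:D}\eqref{D2} and the symplectic neighborhood theorem, a neighborhood of $B$ in $M$ is $\{\mu_1<\epsilon\}\subset\nu$ with the form $\omega|_B+\rd(\mu_1\gamma)$. We choose the identification of normal bundles to be a positive multiple of $\rd s$. Parallel transport along rays identifies $P$ over this neighborhood with the pullback of $\nu$. Its connection form becomes the pulled back one minus $\mu_1\gamma$. The tautological section is homotopic to $s$ on the punctured neighborhood, so it extends to a nowhere vanishing section of $P$ over $M\setminus B$. Pulling back the connection form and changing sign, we get a primitive $\lambda_M$ of $\omega$ on $M\setminus B$ with
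\[
\lambda_M=(\mu_1-1)\gamma\quad\text{near }B .
\]

The normal bundle of $B$ in $D$ is trivialized by $\rd\pi$. So a neighborhood of $B$ in $D$ is a product of $B$ with a disk, with the form $\omega|_B+\rd\mu_2\wedge\rd\theta_2$. Choose a compactly supported function $h(\mu_2)$ on this disk which equals $\mu_2-1$ near the center. Then $\tau=\rd(h\,\rd\theta_2)$ extends to a Thom form of $B$. It is the curvature of a connection on $\cO_D(B)$ which is pulled back from the disk and is trivial outside it. Put
\[
N=P|_D\otimes\cO_D(B)^{-1},\qquad \deg N|_{\sigma_i}=k-1=d .
\]
The connection form $\gamma_N$ of $N$ satisfies $\rd\gamma_N=\tau-\omega|_D$, which equals $-\omega|_B$ near $B$. Parallel transport along rays of the disk therefore identifies $(N,\gamma_N)$ near $B$ with the pullback of $(\nu,\gamma)$. We write $\mu_1$ also for the squared norm on $N$, and $\partial_{\theta_1}$ for the generator of its rotation.

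For small $\epsilon<1$, consider the symplectic manifolds
\[
U_1=\bigl(\{\mu_1<\epsilon\}\subset N,\ \omega|_D+\rd(\mu_1\gamma_N)\bigr),\qquad
U_2=\bigl(M\times\{\mu_2<\epsilon\},\ \omega|_M+\rd\mu_2\wedge\rd\theta_2\bigr).
\]
They share the open subset $\{\mu_1<\epsilon,\ \mu_2<\epsilon\}$. Gluing along it gives a symplectic manifold $(U,\omega)$ which deformation retracts to $D\cup M$. The formulas
\[
\lambda=(\mu_1-1)\gamma_N+h\,\rd\theta_2\ \text{ on }U_1,\qquad
\lambda=\lambda_M+(\mu_2-1)\rd\theta_2\ \text{ on }U_2
\]
agree on the overlap and define a primitive of $\omega$ on $U\setminus(D\cup M)$. On $U_i$ we have
\begin{equation}\label{eq:moment}
\iota_{\partial_{\theta_i}}\omega=-\rd\mu_i,\qquad\lambda(\partial_{\theta_i})=\mu_i-1<0 .
\end{equation}
The symplectic forms of $U$ and of $Z$ agree on $D$ and on $M$, so they define the same class on $D\cup M$. Hence (Z2) also holds for $U$.

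\subsection{The contact boundary}
Let $\varphi:[0,\epsilon)\to[0,2]$ be smooth, with $\varphi(0)=2$, $\varphi'<0$ on $[0,\epsilon/2)$, and $\varphi=0$ on $[\epsilon/2,\epsilon)$. Extend $\varphi(\mu_i)$ by zero outside $U_i$, and put
\[
\Phi=\varphi(\mu_1)+\varphi(\mu_2),\qquad C=\{\Phi\ge1\},\qquad Y_g=\{\Phi=1\}.
\]
The set $C$ is a compact neighborhood of $D\cup M$.

\begin{proposition}\label{prop:cap}
The form $\lambda|_{Y_g}$ is a contact form, $Y_g$ is connected, and $C$ has concave boundary $Y_g$. Moreover $\rg(Y_g,\lambda)\ge g$.
\end{proposition}

\begin{proof}
By \eqref{eq:moment}, the Liouville field $V$ of $\lambda$ satisfies $\rd\mu_i(V)=\mu_i-1$ on $U_i$. So $\rd\Phi(V)>0$ on $C\setminus(D\cup M)$. Thus $V$ points into $C$ along $Y_g$, and its flow lines run from $Y_g$ to $D\cup M$. They identify $C\setminus(D\cup M)$ with $Y_g\times[0,1)$. As $D\cup M$ is connected and has codimension two, $C$ and $Y_g$ are connected.

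Again by \eqref{eq:moment}, the Reeb field is a positive multiple of $\varphi'(\mu_1)\partial_{\theta_1}+\varphi'(\mu_2)\partial_{\theta_2}$. A closed orbit therefore winds $-l_i$ times in the direction $\theta_i$, where $l_1,l_2\ge0$ are not both zero. Its period is $\sum l_i(1-\mu_i)$, with terms having $l_i=0$ omitted. If $(w_1,w_2)$ are the fiber coordinates of one of its points, the disk $z\mapsto(z^{l_1}w_1,z^{l_2}w_2)$ in $U$ bounds the reversed orbit and has area $\sum l_i\mu_i$.

The area of a Reeb surface is the total period of its boundary. Capping it with these disks gives a closed surface in $U$ of the same genus, whose area is the sum of the positive numbers $l_1+l_2$ over the boundary orbits. By (Z2), its genus is at least $g$.
\end{proof}

\subsection{Almost complex structures}\label{ss:J}
Let $\pr:N\to D$ be the projection. On $N$, take the almost complex structure which is standard on the fibers and lifts $J_D$ to the horizontal spaces of $\gamma_N$. A holomorphic map to $N$ is then a $J_D$-holomorphic map $v$ together with a holomorphic section of $v^*N$. This structure is $\omega$-tame near $D$, and it preserves the tangent spaces of $M\cap U_1\subset N|_B$.

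Let $(X,\omega)$ be any symplectic $2n$-manifold without boundary which contains $C$. We call a tame almost complex structure on $X$ \emph{adapted} if it equals the one above near $D$ and makes $M$ an almost complex submanifold. The tame linear complex structures that preserve a given symplectic subspace form a contractible space. So adapted structures exist, and can be prescribed arbitrarily outside $C$.

\section{Invariants}\label{s4}

\subsection{The Abel--Jacobi obstruction}
Fix $X\supset C$ and an adapted $J$. Let $A=[\sigma_1]\in H_2(X;\Z)$, so that
\[
\omega(A)=k,\qquad A\cdot D=d,\qquad A\cdot M=1 .
\]
Let $\Mbar$ be the space of connected stable $J$-holomorphic maps to $X$ of arithmetic genus $g$ and class $A$, without marked points.

\begin{theorem}\label{thm:noncompact}
The space $\Mbar$ is not compact.
\end{theorem}

We use the virtual fundamental class of Gromov--Witten theory in the following form \cite[\S\S4, 5 and 9]{Pa}.

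\begin{theorem}[Pardon]\label{thm:vfc}
Let $\Mbar$ be the space of stable maps of a given genus and class for a tame almost complex structure, and let $e$ be its virtual dimension. If $\Mbar$ is compact, there is a linear map $[\Mbar]^{\mathrm{vir}}:\check H^e(\Mbar;\Q)\to\Q$ with the following property. If an open set $\cU\subset\Mbar$ consists of regular embedded curves, then the induced map $H^e_c(\cU;\Q)\to\Q$ is integration with respect to the canonical orientation of $\cU$.
\end{theorem}

The target need not be closed here. Its compactness serves only to make $\Mbar$ compact, since the charts of the implicit atlas and the gluing theorem \cite[Appendix B]{Pa} are local. Over the regular locus the construction reduces to Poincar\'e duality, which gives the last assertion. No invariance property of the virtual class will be needed.

Let $\cM^*\subset\Mbar$ be the complement of those $\sigma_i$ that represent $A$.

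\begin{lemma}\label{lem:structure}
No map in $\cM^*$ has a non-constant component inside $D$ or inside $M$. A neighborhood of $\sigma_i\in\Mbar$ consists of the graphs of the sections in a ball $\cU_i$ around $0\in H^0(\sigma_i,N)\cong\C^r$. These curves are regular. The canonical orientation of $\cU_i$ differs from the complex one by a sign independent of $i$.
\end{lemma}

\begin{proof}
By (Z1), a non-constant component in $M$ would have area at least $2k$. By Proposition \ref{prop:D}\eqref{D3}, a non-constant component in $D$ is some $\sigma_i$. It then carries all the area and all the genus, so by stability there is no other component.

A stable map near $\sigma_i$ projects to a $J_D$-holomorphic map of area $k$. The projection parametrizes $\sigma_i$ on one component and is constant on the others. Those others lie in fibers of $N$, so they are constant, and again do not occur. The map is therefore a holomorphic section of $N|_{\sigma_i}$. As $d>2g-2$, we have $H^1(\sigma_i,N)=0$ and $\dim_\C H^0(\sigma_i,N)=r$. The normal operator of $\sigma_i$ in $X$ is the direct sum of the surjective complex linear operator on $N|_{\sigma_i}$ and the invertible operator of Proposition \ref{prop:D}\eqref{D4}. This gives regularity. The sign of the orientation is that of the invertible operator, which is the same for all $i$.
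\end{proof}

A holomorphic curve which is not contained in an almost complex hypersurface meets it in isolated points with positive multiplicities \cite[Proposition 7.1]{CM}. Hence we have maps
\[
\ev:\Mbar\to M,\quad u\mapsto u\cap M,\qquad\qquad\dv:\cM^*\to\Sym^d\Sigma,\quad u\mapsto\pi_*(u\cap D).
\]
Both are continuous. Indeed, surround the intersection points of a given curve by small disjoint open subsets of the hypersurface. A nearby stable map meets the hypersurface only in these sets, and by homotopy invariance has the same intersection number with each.

We recall the structure of $\Sym^d\Sigma$ for $d\ge2g-1$ from \cite[Chapter VII, \S2]{ACGH}. There is a vector bundle $\cW\to\Pic^d\Sigma$ of rank $d+1-g=r$, whose fiber at a line bundle is its space of sections. The Abel--Jacobi map $\AJ:\Sym^d\Sigma\to\Pic^d\Sigma$ is the bundle of lines in $\cW$. If $\cW$ is defined using the Poincar\'e bundle normalized at $x_0$, then the dual $\cO(1)$ of the tautological bundle is the line bundle of the divisor $x_0+\Sym^{d-1}\Sigma$.

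Let $\cB\to M$ be the complex line bundle of the divisor $B$. Near $B$ it is the pullback of $\nu$, and its canonical section is the tautological one. The next lemma reflects the symmetry of the resultant: the product of the values of an equation of $M$ on $u\cap D$ equals, up to a unit, the value of an equation of $D$ on $u\cap M$.

\begin{lemma}\label{lem:resultant}
The complex line bundles $\dv^*\cO(1)$ and $\ev^*\cB$ on $\cM^*$ are isomorphic.
\end{lemma}

\begin{proof}
The canonical sections of both bundles vanish exactly on the curves that meet $B$. Elsewhere there is a unique isomorphism taking one section to the other. We show that near any $u_0$ with $p=\ev(u_0)\in B$, it extends continuously by an explicit invertible map.

Let $z$ be a holomorphic coordinate centered at $x_0$. By Proposition \ref{prop:D}\eqref{D1}, its pullback by $\pi\circ\pr$ is a $J$-holomorphic equation for $M$ near $p$. Since $A\cdot M=1$, exactly one non-constant branch of $u_0$ passes through $p$, and it is a graph over a disk $\{|z|\le2\rho\}$. Choose $\rho$ so small that this graph lies in a small ball around $p$, and that $\dv(u_0)$ has no point in the disk other than $x_0$.

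For $u$ near $u_0$, consider the part of its domain which converges to this graph and to any constant components attached to it. This is a nodal curve with one boundary circle, along which $z\circ u$ winds once around $\{|z|\le\rho\}$. Its closed components lie in the ball, so they are constant. By the argument principle, its image over $\{|z|\le\rho\}$ is a single holomorphic disk $f_u$, parametrized so that $z\circ f_u=\mathrm{id}$. The map $f_u$ depends continuously on $u$ in $C^0$, and hence in $C^\infty_{\mathrm{loc}}$.

By \S\ref{ss:J}, $f_u$ is a holomorphic section $w_u$ of $(\pr\circ f_u)^*N$. Its zero divisor is the part of $\dv(u)$ in the disk. Let $R_u(z)$ be the monic polynomial with this divisor. Then $w_u/R_u$ is a nowhere vanishing holomorphic section. Holomorphic frames of $(\pr\circ f_u)^*N$ on a slightly smaller disk can be chosen continuously in $u$, using the Cauchy transform. By Cauchy's formula,
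\[
(w_u/R_u)(0)\in\cB_{\ev(u)}\setminus\{0\}
\]
depends continuously on $u$.

Now $R_u(0)$ is the pullback of a local equation of $x_0+\Sym^{d-1}\Sigma$. So the canonical section of $\dv^*\cO(1)$ is $R_u(0)$ times the pullback of a local frame. The canonical section of $\ev^*\cB$ is $w_u(0)$. Sending the frame to $(w_u/R_u)(0)$ gives the required extension. If the disk is changed, the frame and its image are multiplied by the same non-zero factor, coming from the roots between the two circles. Hence these local extensions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncompact}]
Suppose that $\Mbar$ is compact. By Lemma \ref{lem:structure}, its virtual dimension is $2r$. On $\cU_i\setminus\{0\}$, the map $\dv$ sends a section to its zero divisor, so $\AJ\circ\dv$ is constant there. Therefore $(\AJ\circ\dv,\ev)$ extends to a continuous map
\[
\Psi:\Mbar\to\Pic^d\Sigma\times M .
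\]
Let $\cE=\Psi^*(\cW\boxtimes\cB)$, a complex vector bundle of rank $r$. The target of $\Psi$ has real dimension $2(g+n-1)<2r$. So the Euler class $e(\cE)\in\check H^{2r}(\Mbar;\Q)$ vanishes.

The tautological inclusion $\cO(-1)\subset\AJ^*\cW$ is a nowhere vanishing section of $\AJ^*\cW\otimes\cO(1)$. By Lemma \ref{lem:resultant}, it pulls back to a nowhere vanishing section $\vartheta$ of $\cE$ over $\cM^*$. This section lifts $e(\cE)$ to a class in $H_c^{2r}(\bigsqcup\cU_i;\Q)$, whose integral over $\cU_i$ is the local degree of $\vartheta$ at $\sigma_i$.

To compute that degree, trivialize $\ev^*\cB$ over $\cU_i$. Then $\cE|_{\cU_i}$ is the trivial bundle with fiber $H^0(\sigma_i,N)$. The vector $\vartheta(v)$ spans the line of sections with the same zeros as $v$. That is, $\vartheta(v)=\phi(v)v$ for a continuous function $\phi:\cU_i\setminus\{0\}\to\C^*$. As $r\ge2$, the function $\phi$ has a logarithm. So the local degree is $1$ for the complex orientation.

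By Theorem \ref{thm:vfc} and Lemma \ref{lem:structure},
\[
0=\bigl\langle[\Mbar]^{\mathrm{vir}},e(\cE)\bigr\rangle=\pm\#\{i\mid[\sigma_i]=A\}\ne0,
\]
a contradiction.
\end{proof}

\subsection{The obstruction genus}
The following observation handles degenerate contact forms.

\begin{lemma}\label{lem:limit}
Let $\alpha_l\to\alpha$ be a $C^\infty$-convergent sequence of contact forms on $Y$. Suppose that each $\alpha_l$ has a Reeb surface of genus at most $h$, and that the total periods of their boundaries are bounded. Then $\rg(Y,\alpha)\le h$.
\end{lemma}

\begin{proof}
The periods of closed orbits have a uniform positive lower bound, so the number of boundary circles is bounded. By the Arzel\`a--Ascoli theorem, the boundary orbits converge along a subsequence to closed orbits of $\alpha$. For large $l$ they are homotopic to their limits, and attaching the homotopies gives a Reeb surface for $\alpha$.
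\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W$ be a strong cobordism from $Y_-$ to $Y_g$. After scaling its form by a small constant and inserting a piece of the symplectization of $Y_g$, we can glue $W$ to $C$. Attaching the negative end of the symplectization of $Y_-$ gives a symplectic manifold $X\supset C$ without boundary. If $Y_-=\emptyset$, then $X$ is closed, and Gromov compactness contradicts Theorem \ref{thm:noncompact}. So $Y_-\neq\emptyset$.

Let $\alpha$ be a contact form of $Y_-$. After multiplying $\alpha$ by a small constant, the end of $X$ contains $((-\infty,0]\times Y_-,\rd(e^t\alpha))$, and the same holds for all nearby contact forms of the same contact structure. Suppose first that $\alpha$ is non-degenerate. Choose an adapted $J$ which equals the given cylindrical structure on this end.

By Theorem \ref{thm:noncompact} and Gromov compactness, the curves of $\Mbar$ do not stay in a compact set. Normalizing components, we get a sequence of non-constant closed curves $u_l$ of genus at most $g$ and area at most $k$ which reach arbitrarily far into the end. None of them is contained in the end, where $\omega$ is exact. For every regular level $t_0\le0$, Stokes' theorem gives
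\begin{equation}\label{eq:action}
\int_{u_l^{-1}\{t=t_0\}}u_l^*\alpha\ \le\int_{u_l^{-1}\{t\le0\}}u_l^*\rd\alpha\ =\int_{u_l^{-1}\{t\le0\}}u_l^*\omega\ \le\ k .
\end{equation}
So the Hofer energies are bounded. By SFT compactness \cite{BEHWZ} (see \cite{WenSFT} for tame almost complex structures), a subsequence converges to a holomorphic building of arithmetic genus at most $g$ with at least one level in $\R\times Y_-$. Since the $u_l$ are closed, the lowest level has no negative punctures. A non-constant component of that level has genus at most $g$, and by \eqref{eq:action} its asymptotic orbits have total period at most $k$. Its projection to $Y_-$ is a Reeb surface.

For degenerate $\alpha$, approximate by non-degenerate forms and apply Lemma \ref{lem:limit}. This proves \eqref{main2}. Taking $Y_-=Y_g$ and using Proposition \ref{prop:cap} gives \eqref{main1}.
\end{proof}

\subsection{Algebraic planar torsion}
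We need only a few features of RSFT, all established in \cite{MZ1} and recalled in \cite[\S\S2--3]{MZ2}. For a non-degenerate contact form, there is a complex $(EV,\widehat p)$ spanned by monomials in good Reeb orbits, and $\APT<\infty$ means that $1=\widehat p(x)$ for some $x\in EV$. The differential is assembled from virtual counts of genus zero buildings, and the count of an empty compactified moduli space is zero. An exact cobordism induces a chain map from the convex to the concave end, which preserves $1$ and does not increase total period.

\begin{lemma}\label{lem:APT}
If $\APT(Y)<\infty$, then every contact form $\alpha$ of $Y$ has Reeb genus zero.
\end{lemma}

\begin{proof}
Choose a non-degenerate contact form $\alpha_0>\alpha$ and an element $x$ with $\widehat p(x)=1$. Let $T$ bound the total periods of the finitely many monomials in $x$. Let $\alpha_l\to\alpha$ be non-degenerate contact forms with $\alpha_l<\alpha_0$. The cobordism maps send $x$ to primitives $x_l$ of $1$ whose monomials have total period at most $T$. The term $1$ in $\widehat p(x_l)$ can only come from a genus zero building without negative punctures, whose positive orbits occur in a monomial of $x_l$. A component of its lowest level gives a planar Reeb surface for $\alpha_l$ of total period at most $T$. Now apply Lemma \ref{lem:limit}.
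\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:functor}]
Monotonicity holds because $\preccurlyeq$ is transitive. The empty manifold has Reeb genus $\infty$, which gives the statement about fillings. If $\APT(Y)<\infty$ and $Y_-\preccurlyeq Y$, then $\APT(Y_-)<\infty$ by \cite[Theorem 1.1]{MZ2}. Hence $\G(Y)=0$ by Lemma \ref{lem:APT}.

Disjoint unions of cobordisms show that $\G(Y\sqcup Y')\ge\min\{\G(Y),\G(Y')\}$. Every contact manifold has a symplectic cap \cite{EH,CE,Laz}. So $Y\sqcup Y'\preccurlyeq Y$ and $Y\sqcup Y'\preccurlyeq Y'$, which gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
Since $\G$ is monotone and $\G(Y_g)=g$, there is no cobordism from $Y_h$ to $Y_g$ for $h>g$, and the $Y_g$ lie in different classes. For $1\le j\le h$, put $Y'_j=Y_j\sqcup\dots\sqcup Y_h$. Capping off one component shows that $Y_j'\preccurlyeq Y_{j+1}'$. These relations are strict because $\G(Y_j')=j$.
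\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:APT}]
As $0<\G(Y_g)<\infty$, Proposition \ref{prop:functor} shows that $Y_g$ is not strongly fillable. It also shows that every $Y$ with $Y_g\preccurlyeq Y$, including $Y_g$ itself, has $\APT(Y)=\infty$. Overtwisted manifolds have vanishing contact homology \cite{BvK,CMP}, which means that $\APT=0$.
\end{proof}

\section{Remarks on higher genus invariants}\label{s5}

\subsection{Algebraic torsion}
Moreno and Zhou \cite[\S5.2]{MZ2} describe a grid of torsions which interpolates between $\APT$ and the algebraic torsion of \cite{LW} by bounding the genus of the curves. Every such torsion requires curves without negative punctures. By Theorem \ref{thm:main}, on $Y_g$ such curves are forced in genus at most $g$, and the bound cannot be lowered. We expect that $Y_g$ has finite algebraic torsion, first visible in genus $g$. To prove this, one would run the Euler class argument on moduli spaces of buildings in the completion of $C$ and identify the boundary terms with the SFT differential. That requires coherent virtual chains in positive genus, and we have not carried it out. We also leave open whether $Y_g$ is weakly fillable.

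\subsection{Closed manifolds}
The construction of \S\ref{s2} has a consequence for closed Gromov--Witten theory. For $m\ge1$, the manifold $S_1\times_\Sigma\dots\times_\Sigma S_m$, with the form $2\sum_{j\ge1}\Omega_j+\pi^*\varpi$, satisfies (Z2). So it has no non-constant holomorphic curve of genus less than $g$ for any tame almost complex structure. By the argument in Step 3 of Proposition \ref{prop:D}, the zero section is regular and is the only stable map of genus $g$ in its class. Its Gromov--Witten invariant is therefore $\pm1$. Its first Chern number is $(m-2)(g-1)$, which is positive when $m\ge3$ and $g\ge2$. On a projective manifold, a curve of positive Chern number forces rational curves by Mori's bend and break. That principle thus fails symplectically, even for classes with a non-zero invariant. Flat bundles were recently used by Wu \cite{Wu} in a related way, to construct aspherical symplectic manifolds of positive first Chern degree.

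\end{document}
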